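\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newcommand{\ep}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\D}{\Delta}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\sC}{\mathsf C}
\newcommand{\Vir}{\mathsf{Vir}}
\newcommand{\NSR}{\mathsf{NSR}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1.}}

\title{Crossing symmetry of $\mathcal N=1$ super Liouville theory\\
from bilinear relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

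\begin{document}
\maketitle

\begin{abstract}
In 1996 Rashkov--Stanishkov and Poghossian proposed the structure constants of
$\mathcal N=1$ super Liouville theory. We prove that the four-point function of
Neveu--Schwarz primaries built from these constants is crossing symmetric, for
every central charge outside the half-line $(-\infty,3/2]$.

The proof uses the embedding of two Virasoro algebras into the sum of a free
fermion and the super Virasoro algebra. The resulting bilinear relations are
invariant under crossing. For a degenerate external field they single out the
superconformal blocks among products of Virasoro blocks. It follows that the
difference of the two channels is entire in the external momenta, and an estimate
near the excluded half-line forces it to vanish.
\end{abstract}

\tableofcontents

\section{Introduction}

Super Liouville theory goes back to Polyakov's work on the fermionic string. Its
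three-point structure constants were proposed in \cite{RaS,Pog}. The basic
consistency condition on this proposal is crossing symmetry of the four-point
function. It was tested numerically in \cite{BBNZ,HJS}. Chor\c{a}\.zkiewicz and
Hadasz \cite{CH} derived it at the physical level of rigour from exchange
relations of chiral vertex operators, following Teschner's treatment \cite{Te} of
the bosonic theory. For bosonic Liouville theory with $c>25$, crossing symmetry is
a theorem of Guillarmou, Kupiainen, Rhodes and Vargas \cite{GKRV}, obtained from
the probabilistic construction. To our knowledge the supersymmetric case has no
such construction and no mathematical proof. See \cite{Liu,CMRTZ} for recent
numerical tests.

In this paper we prove crossing symmetry for four Neveu--Schwarz (NS) primaries.
Put $Q=b+b^{-1}$. The central charge is $\frac32+3Q^2$, and momentum $P$
corresponds to the weight $\D=\frac12(Q^2/4-P^2)$. Place fields of momenta
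$P_1,\dots,P_4$ at $0,z,1,\infty$. Integer and half-integer levels of the
intermediate module give two blocks
\[
\cF_0(P|z)=z^{\D-\D_1-\D_2}(1+\dots),\qquad
\cF_1(P|z)=z^{\D-\D_1-\D_2+1/2}\Bigl(\frac1{2\D}+\dots\Bigr).
\]
Let $M=\{P_2+P_1,\,P_2-P_1,\,P_3+P_4,\,P_3-P_4\}$, and let $\pm M$ consist of
these four linear forms and their negatives. In terms of the function
$\Upsilon_b$ of Liouville theory put
$\Upsilon_0(x)=\Upsilon_b(\frac x2)\Upsilon_b(\frac{x+Q}2)$,
$\Upsilon_1(x)=\Upsilon_b(\frac{x+b}2)\Upsilon_b(\frac{x+b^{-1}}2)$ and
\begin{equation}\label{C}
\cC_\nu(P)=4^{\nu}\,\frac{\Upsilon_0(Q+2P)\,\Upsilon_0(Q-2P)}
{\prod_{\mu\in\pm M}\Upsilon_\nu(Q/2+P+\mu)},\qquad \nu=0,1.
\end{equation}
These are the products $CC$ and $-\widetilde C\widetilde C$ of structure
constants in \cite{BBNZ}, up to a factor which is symmetric in the $P_i$ and
independent of $P$ and $\nu$. Let $\Omega=\C\setminus((-\infty,0]\cup[1,\infty))$.

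\begin{thm}\label{main}
Let $\re b>0$ and $|\re P_i|<\re Q/4$. For $P\in i\R$ the blocks $\cF_\nu(P|z)$
converge and continue analytically to $\Omega$. For $z\in\Omega$ the integral
\begin{equation}\label{G}
G(P_1,P_2,P_3,P_4|z)=\int_{i\R}J(P)\,dP,\qquad
J(P)=\sum_{\nu=0,1}\cC_\nu(P)\,\cF_\nu(P|z)\,\cF_\nu(P|\bar z),
\end{equation}
converges absolutely, and
\[
G(P_1,P_2,P_3,P_4|z)=G(P_3,P_2,P_1,P_4|1-z).
\]
\end{thm}

The condition $\re b>0$ covers all central charges outside $(-\infty,3/2]$,
including the physical range $b>0$. We call the operation
$P_1\leftrightarrow P_3$, $z\mapsto1-z$ \emph{crossing}.

Our starting point is the method of Bershtein and Shchechkin \cite{BS}. They
decompose chain vectors along the embedding
$\Vir\oplus\Vir\subset\mathsf F\oplus\NSR$ of \cite{CPSS,La,BBFLT} and insert
powers of $bL_0^{(1)}+b^{-1}L_0^{(2)}$. This writes an NS block as a sum of
products of Virasoro blocks which satisfies Hirota-type equations. They use these
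equations for Painlev\'e $\tau$ functions. We use them to \emph{characterize} NS
blocks.

Suppose that $P_2$ is degenerate. The Virasoro blocks of the two subalgebras then
span finite-dimensional spaces $V^{(1)}$ and $V^{(2)}$. We show that two of the
bilinear equations cut out exactly the NS blocks in $V^{(1)}\otimes V^{(2)}$, and
that they are invariant under crossing. Bosonic crossing symmetry provides an
invariant bilinear form on $V^{(1)}\otimes V^{(2)}$. Restricting this form, we get
crossing symmetry of all degenerate NS correlators.

These correlators are residues of $G$. We deduce that the difference $\cD$ of the
two channels is entire in the $P_i$. As $\eta=\re b\to0$, each channel is at most
of size $\exp\bigl((C-\kappa\sum(\re P_i)^2)/\eta\bigr)$ away from its poles.
For an entire function this bound implies $\cD\to0$, and boundary uniqueness in
$b$ gives $\cD=0$.

Several ingredients come from earlier work. The relation between super Liouville
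structure constants and two bosonic ones appears in \cite{BBFLT,HJ}, and the double
Virasoro subalgebra was recently used to compute blocks in \cite{CWYZ}. The theta
function relating the two solutions of the shift equations is from \cite{Z05}.
Continuation of the bosonic bootstrap in $b$ is argued in \cite{RiS}. We also need
bounds on blocks. Convergence is proved in \cite{GKRV} for $c>25$ and almost all
momenta in the spectrum, and a positive radius for generic complex parameters is
obtained in \cite{LF}. We need a uniform version, so we prove it, but only as a
tool. The new result is Theorem~\ref{main}.

Section~\ref{s2} collects the formulae for blocks and structure constants, and
Section~\ref{s3} contains the estimates. In Section~\ref{s4} we prove that $\cD$
is entire, and in Section~\ref{s5} that it vanishes. Section~\ref{s6} lists what
remains open. One calculation is postponed to Appendix~\ref{app}. Throughout, $C$
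and $\kappa$ denote large and small positive constants.

\section{Conformal blocks and structure constants}\label{s2}

\subsection{Virasoro blocks}

We describe the Virasoro algebra by a pair of periods $\om=(\om_1,\om_2)$. Put
$t=\om_1/\om_2$, $\om_+=\om_1+\om_2$ and
\[
c=1+\frac{6\om_+^2}{\om_1\om_2},\qquad
\D(a)=\frac{\om_+^2/4-a^2}{\om_1\om_2},\qquad
a_{m,n}=\frac{m\om_1+n\om_2}2 .
\]
Let $F(a|z)=z^{\D-\D_1-\D_2}(1+\dots)$ be the block with internal momentum $a$
and external momenta $P_i$. It is invariant under simultaneous rescaling of periods
and momenta. Define the nome $q$ by $z=\theta_2(q)^4/\theta_3(q)^4$, so that
$|q|<1$ for $z\in\Omega$. Define $H=1+\sum_{N\ge1}H_Nq^N$ by
\begin{equation}\label{H}
F=(16q)^{-\frac{a^2}{\om_1\om_2}}\,z^{\frac{c-1}{24}-\D_1-\D_2}
(1-z)^{\frac{c-1}{24}-\D_2-\D_3}\,\theta_3(q)^{\frac{c-1}2-4\sum\D_i}\,H(a|q).
\end{equation}

Put $I_m=\{\frac{1-m}2,\frac{3-m}2,\dots,\frac{m-1}2\}$. By the Kac determinant
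formula, $H_N$ has poles only at $a=\pm a_{m,n}$ with $m,n\ge1$, $mn\le N$. For
$t\notin\mathbb Q$ they are at most simple, and the polar part of $F$ is
\begin{equation}\label{res}
\frac{16^{-mn}R_{m,n}}{a_{m,n}^2-a^2}\,F(a_{m,-n}|z),\qquad
R_{m,n}=\frac{\prod_{\mu\in M}\prod_{k\in I_m,\,l\in I_n}2(\mu+k\om_1+l\om_2)}
{2\prod'_{-m<k\le m,\;-n<l\le n}(k\om_1+l\om_2)} .
\end{equation}
The prime omits $(0,0)$ and $(m,n)$. This formula is due to Zamolodchikov
\cite{Z87}. Its numerator is the fusion polynomial of \cite{FF}, and its
denominator was proved in \cite{Ya}.

\begin{prop}[Zamolodchikov's recursion]\label{rec}
For $t\notin\mathbb Q$, as formal series in $q$,
\begin{equation}\label{recur}
H(a|q)=1+\sum_{m,n\ge1}\frac{\rho_{m,n}(q)}{a_{m,n}^2-a^2},\qquad
\rho_{m,n}(q)=q^{mn}R_{m,n}H(a_{m,-n}|q).
\end{equation}
\end{prop}

Given \eqref{res}, this says that $H_N\to0$ as $a\to\infty$. The argument in
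\cite{Z87} is semiclassical, so we give a proof in Appendix~\ref{app}.

\subsection{$\Vir\oplus\Vir$ decomposition and bilinear relations}

Put $\ep_1=b$, $\ep_2=b^{-1}$, $\cL=\Z\ep_1+\Z\ep_2$ and
$P_{m,n}=(m\ep_1+n\ep_2)/2$. For $b^2\ne1$ the two Virasoro subalgebras of
$\mathsf F\oplus\NSR$ have periods
\[
\om^{(1)}=(2\ep_1,\ep_2-\ep_1),\qquad \om^{(2)}=(\ep_1-\ep_2,2\ep_2).
\]
Objects attached to them carry superscripts $(1)$ and $(2)$. The external momenta
are $P_i$ for both.

Let $2p\in\Z$, and let $\nu\in\{0,1\}$ be the parity of $2p$. For $p\ge0$ put
\begin{gather*}
T_p=\{(i,j)\in\Z_{\ge0}^2:\ i+j\le2p-2,\ i+j\equiv2p\bmod2\},\qquad
s_p(x)=\prod_{(i,j)\in T_p}(x+i\ep_1+j\ep_2),\\
\lambda_p(P)=(-2)^\nu\,
\frac{\prod_{\mu\in\pm M}s_p(P+Q/2+\mu)}{s_{2p}(2P)\,s_{2p}(2P+Q)},\qquad
\lambda_{-p}(P)=\lambda_p(-P).
\end{gather*}
Define
\begin{equation}\label{Phi}
\Phi_\nu(P|z_1,z_2)=\sum_{2p\equiv\nu}\lambda_p(P)\,
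F^{(1)}(P+2p\ep_1|z_1)\,F^{(2)}(P+2p\ep_2|z_2).
\end{equation}
We use the following results of \cite[Proposition~3.2, Theorem~3.2,
Appendix~A]{BS}. Up to a monomial independent of $P$, the series $\Phi_\nu$ is the
matrix element of $z_1^{L_0^{(1)}}z_2^{L_0^{(2)}}$ between the parts of parity
$\nu$ of two $\mathsf F\oplus\NSR$ chain vectors. In particular
$\cF_\nu(P|z)=\Phi_\nu(P|z,z)$. Moreover,
\begin{equation}\label{bil}
D^1\Phi_\nu=0,\qquad (1-z)\,D^3\Phi_\nu=Q(1+z)\,D^2\Phi_\nu,
\end{equation}
where $D^k\Phi=(\ep_1z_1\partial_1+\ep_2z_2\partial_2)^k\Phi|_{z_1=z_2=z}$.
At each order these are identities of rational functions of the parameters.

The leading term of the $p$-th summand of \eqref{Phi} has total degree
$\D-\D_1-\D_2+2p^2$, with NS weights. On this term
$\ep_1z_1\partial_1+\ep_2z_2\partial_2$ has the eigenvalue $h_p=2p(P+pQ)$.

Substituting \eqref{H} into \eqref{Phi} gives, again with NS weights $\D_i$,
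\begin{gather}
\cF_\nu=\Pi(z)\,\theta_3(q)^{\frac32Q^2-4\sum\D_i}(16q)^{-P^2/2}\,\cH_\nu,\qquad
\Pi(z)=z^{\frac{Q^2}8-\D_1-\D_2}(1-z)^{\frac{Q^2}8-\D_2-\D_3},\label{HNS}\\
\cH_\nu=\sum_{2p\equiv\nu}\Lambda_p(P)\,q^{2p^2}H^{(1)}(P+2p\ep_1|q)\,
H^{(2)}(P+2p\ep_2|q),\qquad \Lambda_p=16^{2p^2}\lambda_p.\label{Hsum}
\end{gather}

We record the shape of $\Lambda_p$ for $p>0$. The row $i+j=v$ of $T_p$ has $v+1$
points, and the rows $2v$ and $2v+2$ of $T_{2p}$ together have $4(v+1)$ points.
Order the latter by the first coordinate and assign them, four at a time, to the
former. A point assigned to $(i,j)$ is then at bounded distance from $(2i,2j)$.
Hence
\begin{equation}\label{shape}
\Lambda_p=\Bigl(\frac{-8}{2P(2P+Q)}\Bigr)^{\nu}\prod_w\Bigl(1+\frac{O(1)}w\Bigr),
\end{equation}
where $w$ runs over the linear factors of $s_{2p}(2P)s_{2p}(2P+Q)$, except for
$2P$ and $2P+Q$ when $\nu=1$. The $O(1)$ is uniform in $p$ and $P$.

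\subsection{Structure constants}

For $\re\om_1,\re\om_2\ne0$ let $U(x|\om)$ be the even meromorphic function given
near $x=0$ by
\begin{equation}\label{U}
\log U(x|\om)=\int_0^\infty\Bigl(\frac{x^2e^{-\xi}}{\om_1\om_2}-
\frac{\sinh^2(x\xi/2)}{\sinh(\om_1\xi/2)\sinh(\om_2\xi/2)}\Bigr)\frac{d\xi}\xi .
\end{equation}
Thus $U(x|b,b^{-1})=\Upsilon_b(Q/2+x)$, and changing the sign of one period
inverts $U$. For periods in the right half-plane $U$ is entire, its zeros are
$\pm(\om_+/2+\Z_{\ge0}\om_1+\Z_{\ge0}\om_2)$, and
$U(\lambda x|\lambda\om)=\lambda^{x^2/\om_1\om_2}U(x|\om)$. In all cases the usual
shift relation reads
\begin{equation}\label{shift}
\frac{U(x+\om_1/2)}{U(x-\om_1/2)}=\gamma\Bigl(\frac12+\frac x{\om_2}\Bigr)
(\pm\om_2)^{2x/\om_2},\qquad \gamma(y)=\frac{\Gamma(y)}{\Gamma(1-y)},
\end{equation}
with $\re(\pm\om_2)>0$, and likewise with the periods exchanged. The bosonic
analogue of \eqref{C} is
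\[
\sC(a)=\frac{U(2a+\om_+/2)\,U(2a-\om_+/2)}{\prod_{\mu\in\pm M}U(a+\mu)} .
\]

Put $\sigma_0=Q/2$, $\sigma_1=(\ep_2-\ep_1)/2$ and
$U_\nu(x)=\prod_\pm U(x\pm\sigma_\nu|2\ep_1,2\ep_2)$. By the scaling law,
$U_\nu(x)=2^{x^2/2+Q^2/8-\nu/2}\,\Upsilon_\nu(Q/2+x)$. From now on we write
\begin{equation}\label{C2}
\cC_\nu(P)=4^{-\nu}\,\frac{U_0(2P+Q/2)\,U_0(2P-Q/2)}{\prod_{\mu\in\pm M}U_\nu(P+\mu)} .
\end{equation}
This differs from \eqref{C} by a nonzero factor depending only on $b$ and
$\sum P_i^2$, which does not affect Theorem~\ref{main}. The zeros of $U_\nu$ are
$\pm(Q/2+i\ep_1+j\ep_2)$ with $i,j\ge0$ and $i+j\equiv\nu$.

\begin{lem}[cf.\ \cite{BBFLT,HJ}]\label{HJ}
Let $\re b>0$ and $|b|<1$. There is $A=A(b)\ne0$ such that for all $p$
\[
\sC^{(1)}(P+2p\ep_1)\,\sC^{(2)}(P+2p\ep_2)=A^{-6}\,\lambda_p(P)^2\,\cC_\nu(P).
\]
\end{lem}

\begin{proof}
By evenness we may take $p\ge0$. Put
$Y_p(x)=U(x+2p\ep_1|\om^{(1)})\,U(x+2p\ep_2|\om^{(2)})$. It suffices to show that
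\[
Y_p(x)=\pm A\,U_\nu(x)/s_p(x+Q/2)^2 ,
\]
with a sign depending only on $p$. For $p=0,\frac12$ this follows from \eqref{U},
from $\sigma_0^2-\sigma_1^2=1$, and from the identity
\[
\frac{e^{\pm2p\ep_1\xi}}{\sinh\ep_1\xi}-\frac{e^{\pm2p\ep_2\xi}}{\sinh\ep_2\xi}
=\frac{2\sinh(\sigma_1\xi)\cosh(\sigma_\nu\xi)}{\sinh\ep_1\xi\,\sinh\ep_2\xi}.
\]
Next, \eqref{shift} and $\gamma(y+1)=-y^2\gamma(y)$ give
$Y_p/Y_{p+1}=\pm\prod_{i+j=2p}(x+Q/2+i\ep_1+j\ep_2)^2$. This is the induction step.
\end{proof}

\section{Estimates on conformal blocks}\label{s3}

We shall use an elementary remark. Take at most $N$ terms $w_j$ of an arithmetic
progression in $\C$ with step of modulus at least $\sigma$, and suppose
$|w_j|\ge d$. After two terms are removed, the remaining moduli are at least
$\sigma,\sigma,2\sigma,2\sigma,\dots$. Hence
\begin{equation}\label{prog}
\begin{aligned}
\sum\log\Bigl(1+\frac X{|w_j|}\Bigr)&\le2\log\Bigl(1+\frac Xd\Bigr)
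+2\sum_{j=1}^N\log\Bigl(1+\frac X{j\sigma}\Bigr),\\
\sum\log^+\frac X{|w_j|}&\le2\log^+\frac Xd+\frac{2X}\sigma .
\end{aligned}
\end{equation}

\subsection{The Virasoro case}

\begin{prop}\label{est}
Let $\om$ range over a compact subset of $(\C^*)^2$, let the $P_i$ be bounded, and
let $0<\varrho<1$. There is $C$ such that for all $N$ and $a$
\[
|H_N(a)|\le C\varrho^{-N}d^{-C\sqrt N},\qquad
d=\min\bigl(1,\ |a\pm a_{m,n}|:\ mn\le N\bigr).
\]
\end{prop}

\begin{proof}
Rescale so that $\om=(t,1)$. Put
\[
\chi(t)=\inf_{(k,l)\ne(0,0)}(|k|+|l|)^2|kt+l|,\qquad Z(t)=(2+|t|)/\chi(t).
\]
We have $\chi(t)\ge\min(1,|\im t|)$, and in any real unit interval the set
$\{\chi<\delta\}$ has measure $O(\delta)$. So $\log Z$ is locally integrable on
$\C$, and integrable on $\R$ against $dt/(1+t^2)$. We call a real $t$ Diophantine
if $\chi(t)>0$.

\step1 Let $\chi(t)>0$. In $R_{m,n}$ match the four numerator factors labelled by
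$(k,l)$ with the denominator factors labelled by $(2k,2l)+\{0,1\}^2$. Two numerator
factors have no partner. Every other ratio is $1+O(2+|t|)/w$, where $w$ is its
denominator. Applying \eqref{prog} along the longer side of the rectangle, we get
\[
\log|R_{m,n}|\le C\min\bigl(Z\sqrt{mn}\,\log(2mn),\ mn\log Z\bigr).
\]
Also $|a_{m',n'}^2-a_{m,-n}^2|\ge\kappa\chi^2(mnm'n')^{-4}$. Let $\rho_{m,n,N}$ be
the coefficient of $q^N$ in $\rho_{m,n}$. Iteration of \eqref{recur} writes it as a
sum over at most $C^N$ chains $(m_i,n_i)$ with $\sum m_in_i=N$. Hence
\begin{equation}\label{crude}
|\rho_{m,n,N}|\le Z(t)^{CN}.
\end{equation}
Moreover, $\rho_{m,n,N}$ is polynomial in the $P_i$ and rational in $t$, with only
real poles.

\step2 Let $t$ be Diophantine. By \eqref{recur} the sequence $h=(H(a_{m,-n}|q))$
solves an equation $h=1+\mathcal K(q)h$. Consider it in the Banach space of
sequences of size $O((mn)^4)$. By Step~1, $\mathcal K(q)$ is a sum of rank one
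operators which converges in norm, locally uniformly in $|q|<1$, and
$\mathcal K(0)=0$. By the analytic Fredholm theorem $h$ is meromorphic in $|q|<1$
and regular at $0$. On any compact set free of poles of $h$, the functions
$\rho_{m,n}$ decay exponentially in $mn$.

Fix $q_0\ne0$ in the disc. Let $k\ge0$ be minimal such that all
$(q-q_0)^k\rho_{m,n}$ are regular at $q_0$. Their values $r_{m,n}$ at $q_0$ decay
exponentially, by the maximum principle. Put
$r(a)=\lim_{q\to q_0}(q-q_0)^kH(a|q)$. We claim that
\begin{equation}\label{asym}
r(a)=\alpha\,a^{-2j}\bigl(1+O(|\im a|^{-2})\bigr)\quad\text{as }|\im a|\to\infty,
\end{equation}
for some $\alpha\ne0$ and $j\ge0$. For $k=0$ this holds with $\alpha=1$, $j=0$. For
$k>0$ consider the measure on $\R$ with masses $r_{m,n}$ at the distinct points
$\pm a_{m,n}$. It is even and nonzero, and its Fourier transform is analytic in a
strip. So one of its even moments is nonzero, and the first such moment gives
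\eqref{asym}.

\step3 We show that $k=0$. Choose $b^2=t/(t+2)$, so that $t^{(1)}=t$. All periods
of both subalgebras are real multiples of $b$, and $t^{(2)}=-1/(t+2)$ is
Diophantine. Let $k_i,r_i$ be the data of Step~2 for the two subalgebras at $q_0$.
The first relation in \eqref{bil} with $\nu=0$ reads
\[
\sum_{p\in\Z}\Lambda_p(P)\,q^{2p^2}
\bigl(h_p+\ep_1q\partial_q^{(1)}+\ep_2q\partial_q^{(2)}\bigr)
H^{(1)}(P+2p\ep_1|q)\,H^{(2)}(P+2p\ep_2|q)=0,
\]
where $\partial_q^{(i)}$ acts on $H^{(i)}$. Take $P=iyb$ with $y\to+\infty$. By
\eqref{shape}, $\Lambda_p\to1$ and $|\Lambda_p|\le e^{Cp^2/y}$. So for large $y$
the identity continues meromorphically in $q$ to $q_0$. Its coefficient of
$(q-q_0)^{-k_1-k_2-1}$ gives
\[
(\ep_1k_1+\ep_2k_2)\sum_{p\in\Z}\Lambda_p(P)\,q_0^{2p^2}\,
r_1(P+2p\ep_1)\,r_2(P+2p\ep_2)=0.
\]
By \eqref{asym} and dominated convergence, the sum multiplied by $P^{2j_1+2j_2}$
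tends to a nonzero multiple of $\theta_3(q_0^2)\ne0$. Since $b^2$ is irrational,
$k_1=k_2=0$.

Thus the $\rho_{m,n}$ are holomorphic in $|q|<1$, and they are bounded on smaller
discs uniformly in $m,n$. Hence $\log^+\max_{m,n}|\rho_{m,n,N}|=o(N)$ for
Diophantine $t$ and all $P_i$.

\step4 Let $B_N(t)$ be the supremum of $\max(1,|\rho_{m,n,N}|)$ over $m,n$ and over
our bounded set of $P_i$. For non-real $t$, apply the Poisson inequality in the
half-plane containing $t$ and in a larger polydisc in the $P_i$. Step~3,
\eqref{crude} and dominated convergence give $\log B_N(t)=o(N)$. By \eqref{crude}
again, $N^{-1}\log B_N\to0$ in $L^1_{\rm loc}(\C)$.

\step5 Let $t_0$ lie in a compact subset of $\C^*$ and let $\delta$ be small. As a
function of $t\neq0$, $H_N$ becomes regular after multiplication by
$\prod_{mn\le N,\pm}(mt+n\pm2a)$. Denote by $\langle\cdot\rangle$ the mean over
$\delta/2<|t-t_0|<\delta$. Jensen's formula and \eqref{recur} give
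\[
\log|H_N(t_0)|\le\langle\log B_N\rangle
+\Bigl\langle\log\sum_{mn\le N}|a_{m,n}^2-a^2|^{-1}\Bigr\rangle
+\sum_{mn\le N,\,\pm}\log^+\frac{\delta m}{|mt_0+n\pm2a|}.
\]
The first term is $o(N)$, uniformly in $t_0$. The second is at most
$O(\log2N)$, uniformly in $a$, by concavity of the logarithm and the bound
$\langle|a_{m,n}^2-a^2|^{-1/2}\rangle\le C/\delta$.

We estimate the third term by \eqref{prog}, for each sign. For
$m\le\delta^{-1/4}\sqrt N$ the sum over $n$ is at most $2\delta m+O(\log(2N/d))$.
For larger $m$ we have $n<\delta^{1/2}m$, so a nonzero term has $m_0/2<m<2m_0$,
where $m_0=|2a/t_0|$. Then $m_0>\sqrt N/2$, there are at most $2N/m_0$ values of
$n$, and for each of them the sum over $m$ is at most
$4\delta m_0/|t_0|+O(\log(2N/d))$. In total the third term is at most
$C\delta^{1/2}N+O_\delta(\sqrt N\log(2N/d))$, with $C$ independent of $\delta$. It
remains to take $\delta$ small.
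\end{proof}

\subsection{The NS case and convergence of the integrals}

By the Kac determinant formula for $\NSR$ (see \cite{IK}), the coefficients of
$\cH_\nu$ have poles only at $\pm P_{m,n}$ with $m,n\ge1$ and $m+n$ even.

\begin{prop}\label{estNS}
Let $b$ range over a compact set on which $b^2\ne0,1$, and let the $P_i$ be
bounded. Suppose that $P$ is at distance at least $d\le1$ from these poles. Then
$\cH_\nu$ converges for $|q|<1$, and locally uniformly in $q$
\[
|\cH_\nu(P|q)|\le C\exp\bigl(C\log^2(2/d)\bigr).
\]
\end{prop}

\begin{proof}
Consider the coefficient of $q^N$ in \eqref{Hsum}, $N>0$. It has polynomially many
terms, all with $|p|\le\sqrt N$. Their poles lie among $O(N^2)$ points of
$\frac12\cL$. Choose a circle about $P$, of radius less than $d/2$, which is at
distance at least $\kappa d/N^2$ from these points. On it, apply
Proposition~\ref{est} to $H^{(i)}$, and apply \eqref{prog} to each row of
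\eqref{shape}. This bounds the coefficient by $C\varrho^{-N}d^{-C\sqrt N}$ for any
$\varrho<1$. The maximum principle gives the same bound at $P$. Now sum over $N$.
\end{proof}

For $\re P=0$ the coefficients are holomorphic in $\re b>0$. So in this case the
bound extends to $b=1$ by the maximum principle.

For periods in the right half-plane,
$U(x)=\Gamma_2(\om_+/2)^2/\prod_\pm\Gamma_2(\om_+/2\pm x)$. Barnes' asymptotic
formula \cite{Ba} states that, locally uniformly in $\om$,
\begin{equation}\label{barnes}
\log\Gamma_2(y)=-\frac{y^2}{2\om_1\om_2}\Bigl(\log y-\frac32\Bigr)+O(|y|\log|y|)
\end{equation}
as $y\to\infty$ with $\re y$ bounded below. Hence in vertical strips
$|\cC_\nu(P)|=16^{-y^2}e^{O(|y|\log|y|)}$, where $y=\im P\to\pm\infty$. By
\eqref{HNS} we get $J(P)=O(e^{-\kappa y^2})$, locally uniformly in all parameters.
This proves the convergence statements of Theorem~\ref{main}, and shows that $G$ is
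holomorphic in $b$ and the $P_i$.

The same argument applies to the bosonic integral with $\om=(b,b^{-1})$,
\begin{equation}\label{GVir}
\int_{i\R}\sC(a)\,F(a|z)\,F(a|\bar z)\,da .
\end{equation}
Let $0<b<1$, $-Q/4<P_i<0$ and $|z|<1$. Then \cite[Theorem~1.1]{GKRV} identifies
\eqref{GVir} with the probabilistic Liouville four-point function, up to a factor
symmetric in the $P_i$. That function is M\"obius covariant, so \eqref{GVir} is
invariant under crossing when $|z|,|1-z|<1$. By analytic continuation it is
invariant for all $\re b>0$, $|\re P_i|<\re Q/4$ and $z\in\Omega$.

\section{Poles of the four-point function}\label{s4}

In this section $\re b>0$, $|b|<1$, and $b^2$ is non-real and transcendental.
``Generic'' means outside a countable union of hypersurfaces.

\subsection{Residues and degenerate Virasoro correlators}

For non-real $t$ all zeros of $U$ are simple. In \eqref{GVir} the double poles of
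the product of blocks are cancelled by double zeros of the numerator of $\sC$. The
same holds in \eqref{G}, because the poles of NS blocks are simple (see
Lemma~\ref{refl}). So the poles of either integrand form a right family
$-\mu+\om_+/2+\ell$ and a left family $-\mu'-\om_+/2-\ell'$. Here
$\mu,\mu'\in\pm M$, and $\ell,\ell'$ are non-negative integer combinations of the
periods. For the $\nu$-th term of $J$ the periods are $\ep_1,\ep_2$, and
$\ell,\ell'$ have parity $\nu$.

As in \cite{Te}, we continue the integral in the $P_i$ by deforming a compact part
of the contour so that it separates the two families. This is possible off the
locally finite set of hyperplanes
\begin{equation}\label{hyp}
2\zeta:=\mu-\mu'-(\om_++\ell+\ell')=0 .
\end{equation}
Near a generic point of such a hyperplane, finitely many pairs of simple poles
$P_*\mp\zeta$ pinch the contour, where $P_*=(\ell-\ell'-\mu-\mu')/2$. For a
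function $f$ put $f^\sharp(P_*)=-\lim_{\zeta\to0}\zeta^2f(P_*)$. The integral has
at most a simple pole in $\zeta$. Its residue is a fixed nonzero constant times the
sum of $f^\sharp(P_*)$ over the pinch points, where $f$ is the integrand.

\begin{lem}\label{degVir}
Let $t$ be non-real, $P_2=a_{r,s}$ with $r,s\ge1$, and let $P_1,P_3,P_4$ be
generic. Put $c(a)=\sC^\sharp(a)$ if both periods have positive real part, and
$c(a)=\sC(a)$ if their real parts have opposite signs. Then the sum
\[
\sum_{a\in P_1+I_r\om_1+I_s\om_2}c(a)\,F(a|z)\,F(a|\bar z)
\]
has finite nonzero coefficients and is invariant under crossing.
\end{lem}

\begin{proof}
In the first case rescale to $\om_1\om_2=1$ and take the residue of \eqref{GVir}
at $P_2=a_{r,s}$. The pinch points are those in the statement and their negatives,
which contribute equally.

In the second case rotate both periods into the right half-plane, put
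$U^+(x)=U(e^{i\vartheta}x|e^{i\vartheta}\om)$, and let $\sC^+$ be built from $U^+$.
The function $\Theta=U^+/U$ is even and entire, with simple zeros exactly at
$\om_+/2+\Z\om_1+\Z\om_2$. By \eqref{shift}, for each lattice vector $w$ there is
$\beta_w$ such that $\Theta(x+w/2)=\pm e^{\beta_wx}\Theta(x-w/2)$. It follows that
$E=\sC^+/\sC$ is periodic in $a$. So $E^\sharp$ takes the same value at all points
of the sum. At $a=P_1+w/2$, with $w=2a_{r,s}-\om_+$, this value is a nonzero
constant times
\[
\frac{\Theta(2P_1-\om_+/2+w)}{\Theta(2P_1-\om_+/2)
\prod_{\pm,\pm}\Theta(P_1+w/2\pm P_3\pm P_4)}
=\frac{{\rm const}\cdot e^{2\beta_wP_1}}{\prod_{\pm,\pm}\Theta(P_1+w/2\pm P_3\pm P_4)} .
\]
Under $P_1\leftrightarrow P_3$ the last numerator and denominator are both
multiplied by $e^{2\beta_w(P_3-P_1)}$. So $E^\sharp$ is invariant, and the claim
follows from the first case.
\end{proof}

\subsection{Degenerate NS correlators}

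This is the central step of the paper.

\begin{thm}\label{degNS}
Let $P_2=P_{r,s}$ with $r,s\ge1$ and $r+s$ even, and let $P_1,P_3,P_4$ be generic.
Then $\sum_{v\in I_r,\,u\in I_s}J^\sharp(P_1+v\ep_1+u\ep_2)$ is invariant under
crossing.
\end{thm}

\begin{proof}
Put $k=(r+s)/2$. Then $P_2=a^{(1)}_{k,s}=a^{(2)}_{r,k}$.

\step1 \emph{The invariant form.} Let $V^{(1)}$ and $V^{(2)}$ be the spans of the
functions
\[
F^{(1)}\bigl(P_1+2j\ep_1+u(\ep_2-\ep_1)\bigr),\qquad
F^{(2)}\bigl(P_1+2j'\ep_2+v(\ep_1-\ep_2)\bigr),
\]
with $j,j'\in I_k$, $u\in I_s$, $v\in I_r$. In each family the exponents at $z=0$
are distinct, so the functions are linearly independent. Since $z$ and $\bar z$ can
be treated as independent variables, Lemma~\ref{degVir} is an equality of
nondegenerate symmetric tensors. Therefore the crossed blocks span the same spaces
$V^{(i)}$. Inverting the product of the two tensors, we obtain a symmetric bilinear
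form $B$ on $V=V^{(1)}\otimes V^{(2)}$. It is diagonal in the product basis of
either channel, with entries $1/(c^{(1)}c^{(2)})$.

\step2 \emph{The invariant subspace.} Let $W\subset V$ be the space of solutions of
\eqref{bil}. Put $\nabla^k\Phi=(\ep_1\partial_1+\ep_2\partial_2)^k\Phi|_{z_1=z_2=z}$.
When $\nabla^1\Phi=0$, one has
\[
D^2\Phi=z^2\nabla^2\Phi-z(\nabla^0\Phi)',\qquad
D^3\Phi=z^3\nabla^3\Phi+3Qz^2\nabla^2\Phi-Qz(\nabla^0\Phi)'.
\]
So \eqref{bil} is equivalent to
\[
\nabla^1\Phi=0,\qquad z(1-z)\nabla^3\Phi+2Q(1-2z)\nabla^2\Phi+2Q(\nabla^0\Phi)'=0.
\]
These equations are invariant under $z_i\mapsto1-z_i$. Hence both channels define
the same subspace $W$.

\step3 \emph{NS blocks lie in $W$.} Let $P=P_1+v\ep_1+u\ep_2$ and
$\nu\equiv k-1+u+v$. This is the parity for which $\cC_\nu$ is pinched at $P$. Put
$\Phi_{u,v}=\Phi_\nu(P)$ and write $p=j-(u+v)/2$. The $p$-th summand of \eqref{Phi}
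is then a product of the functions of Step~1, with $j'=j$.

For $p\ge0$ the only factor of $\lambda_p$ that can vanish is
$s_p(P+Q/2-P_1-P_2)$. Its argument is $-i\ep_1-i'\ep_2$ with $i,i'\ge0$ and
$i+i'=k-1-u-v$. So it vanishes exactly when $j\ge(k+1)/2$. Similarly, for $p\le0$
the coefficient vanishes exactly when $j\le-(k+1)/2$. Thus $\lambda_p\ne0$ if and
only if $j\in I_k$, and $\Phi_{u,v}\in W$.

\step4 \emph{They span $W$.} The equations do not mix terms whose total exponents
at $0$ are different modulo $\Z$. In the total exponent of a basis vector of $V$,
the coefficient of $P_1$ is
\[
-\frac{2(j-j')}{\ep_2-\ep_1}-\frac u{\ep_1}-\frac v{\ep_2}.
\]
It determines $j-j'$, $u$ and $v$. When these are fixed, the exponent depends on
$j$ through
\[
2j^2-2j(u+v)-4j(j-j')\ep_2/(\ep_2-\ep_1).
\]
So a basis vector with $j\ne j'$ is alone in its class modulo $\Z$. The leading
coefficient of $D^1$ on it is proportional to the difference of the squares of its
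two momenta, which is nonzero. Such vectors therefore do not occur in $W$.

Now fix $u,v$ and take a nonzero solution with coefficients $x_p$ along the vectors
with $j=j'$. Let $|p|$ be minimal with $(x_p,x_{-p})\ne0$. If $p\neq0$, the lowest
order of \eqref{bil} gives
\[
\sum_\pm x_{\pm p}h_{\pm p}=0,\qquad \sum_\pm x_{\pm p}h_{\pm p}^2(h_{\pm p}-Q)=0.
\]
Up to sign, the determinant is $h_ph_{-p}(h_p-h_{-p})(4p^2-1)Q$. It is nonzero for
$|p|\ge1$. So a solution is determined by $x_0$ when $\nu=0$. When $\nu=1$ it is
determined by $x_{\pm1/2}$, and these satisfy one nontrivial relation. Hence the
$\Phi_{u,v}$ form a basis of $W$.

\step5 \emph{Restriction of the form.} The vectors $\Phi_{u,v}$ are
$B$-orthogonal, since they involve disjoint sets of basis vectors. By
Lemma~\ref{HJ}, each of the $k$ summands of $\Phi_{u,v}$ contributes the same
amount to its norm:
\[
B(\Phi_{u,v},\Phi_{u,v})=\sum_{j\in I_k}\frac{\lambda_p^2}{c^{(1)}c^{(2)}}
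=\frac{kA^6}{\cC_\nu^\sharp(P)} .
\]
So $B|_W$ is nondegenerate, and its inverse is
$(kA^6)^{-1}\sum\cC_\nu^\sharp\,\Phi_{u,v}\otimes\Phi_{u,v}$. Neither $B$ nor $W$
depends on the channel, so the same is true of this tensor. Evaluating it at
$(z,z)$ and $(\bar z,\bar z)$ proves the theorem.
\end{proof}

\subsection{Cancellation of the remaining poles}

\begin{lem}\label{refl}
The poles of the blocks $\cF_\nu$ are simple. For generic $P_i$ and $m,n\ge0$ with
$m+n$ even, $J(P_{m,n})=-J(P_{m,-n})$.
\end{lem}

\begin{proof}
If $mn=0$, the numerator of \eqref{C2} vanishes and so do both sides. Let
$m,n\ge1$.

\step1 We first prove the bosonic identity. For periods in the right half-plane
and $t$ non-real,
\begin{equation}\label{reflVir}
\lim_{a\to a_{m,n}}\sC(a)F(a|z)F(a|\bar z)
=-\sC(a_{m,-n})F(a_{m,-n}|z)F(a_{m,-n}|\bar z).
\end{equation}
Iterating \eqref{shift} gives
\[
\prod_\pm\frac{U(x\pm a_{m,n})}{U(x\pm a_{m,-n})}
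=\prod_{k\in I_m,\,l\in I_n}\bigl(-(x+k\om_1+l\om_2)^2\bigr).
\]
Take $x=\mu\in M$. The ratio of the denominators of $\sC$ at $a_{m,n}$ and
$a_{m,-n}$ is then $16^{-2mn}$ times the square of the numerator of $R_{m,n}$. Next
use the formula for $(2m,2n)$ with $x=\om_+/2+2\delta$. The ratio of the numerators
of $\sC$ at $a_{m,n}+\delta$ and $a_{m,-n}$ is, to leading order,
\[
-(2\delta)^2(2a_{m,n})^2{\prod}'(k\om_1+l\om_2)^2 .
\]
The sign arises because
$U(\om_+/2-2\delta-2a_{m,n})\sim-U(\om_+/2+2\delta-2a_{m,n})$ at this simple zero.
Together with \eqref{res} this gives \eqref{reflVir}.

\step2 At $P=P_{m,n}$ the radical of the NS Verma module is an irreducible Verma
module of momentum $P_{m,-n}$, generated at level $mn/2$. At each level the Kac
determinant vanishes to an order equal to the dimension of the radical \cite{IK}.
So the chain vectors have at most simple poles, with residues in the radical.

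The residues satisfy the recursion relations of chain vectors
\cite[Section~3.1]{BS}. These relations determine the part of each parity up to a
scalar. The other chain vector, viewed as a linear functional, is regular, and its
restriction to the radical satisfies the dual relations. The operators $L_0^{(i)}$
preserve the tensor product of the radical with the fermion module. Hence there are
scalars $\alpha_\nu$ such that, with indices modulo $2$,
\begin{equation}\label{resNS}
\Phi_\nu(P_{m,n}+\delta)=\frac{\alpha_\nu}\delta\,\Phi_{\nu+n}(P_{m,-n})+O(1).
\end{equation}

\step3 Choose $p>0$ with $2p\equiv\nu$, and put $K=(m+n)/2+2p$, $p'=p+n/2$. The
$p$-th summand at $P_{m,n}$ has momenta $a^{(1)}_{K,n}$ and $a^{(2)}_{m,K}$. The
$p'$-th summand at $P_{m,-n}$ has momenta $a^{(1)}_{K,-n}$ and $a^{(2)}_{m,K}$. The
coefficients $\lambda_p(P_{m,n})$ and $\lambda_{p'}(P_{m,-n})$ are finite and
nonzero.

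Extract from \eqref{resNS} the leading power of $z_2$ in these summands. Any other
summand has second momentum $a^{(2)}_{m,K'}$. Its exponent of $z_2$ is different
modulo $\Z$ unless $K'=-K$, and then it is larger by $mK$. So the other summands do
not contribute, and
\[
\lambda_p(P_{m,n})\,F^{(1)}(a^{(1)}_{K,n}+\delta)=
\frac{\alpha_\nu}\delta\,\lambda_{p'}(P_{m,-n})\,F^{(1)}(a^{(1)}_{K,-n})+O(1).
\]
Now apply Lemma~\ref{HJ} to both summands. The common factor
$\sC^{(2)}(a^{(2)}_{m,K})$ is finite and nonzero. So \eqref{reflVir} yields
$\lim_{\delta\to0}\alpha_\nu^2\delta^{-2}\cC_\nu(P_{m,n}+\delta)
=-\cC_{\nu+n}(P_{m,-n})$. By \eqref{resNS} this is the claim.
\end{proof}

Let $\cD=G(P_1,P_2,P_3,P_4|z)-G(P_3,P_2,P_1,P_4|1-z)$.

\begin{prop}\label{entire}
$\cD$ extends to an entire function of $(P_1,\dots,P_4)$.
\end{prop}

\begin{proof}
The hyperplanes \eqref{hyp} have the form $\mu-\mu'=r\ep_1+s\ep_2$, with $r,s\ge1$
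and $r+s$ even.

If $\mu'=-\mu$, the pinch points are $P_{m,n}$ with $m\in2I_r$, $n\in2I_s$. Since
$J$ is even, Lemma~\ref{refl} shows that their contributions cancel. So neither
channel has a pole on these hyperplanes.

Otherwise $\mu-\mu'$ is one of $\pm2P_i$ or $\pm P_1\pm P_2\pm P_3\pm P_4$. These
forms make up a root system of type $D_4$, which is the same for both channels. Its
Weyl group acts on $M$, and on the crossed $M$, by permutations with an even number
of sign changes. (This is the flavour symmetry familiar from \cite{AGT}.) Such
transformations preserve $R_{m,n}$, $\lambda_p$, $\cC_\nu$ and $\sum P_i^2$. By
\eqref{recur} and \eqref{Hsum} they preserve $\cH_\nu$. The factor $\Pi$ in
\eqref{HNS} is invariant under crossing. Hence $\cD/(\Pi(z)\Pi(\bar z))$ is Weyl
invariant.

The Weyl group is transitive on roots, so it suffices to consider
$2P_2=r\ep_1+s\ep_2$. There the pinch points are those of Theorem~\ref{degNS} and
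their negatives, and the residue of $\cD$ vanishes by that theorem. Thus $\cD$ is
holomorphic outside a set of codimension two, hence everywhere.
\end{proof}

\section{Proof of the crossing symmetry conjecture}\label{s5}

Fix $z\in\Omega$. Let $b=\eta-i\beta$ with $\frac13\le\beta\le\frac12$. Let
$|P_i|\le2R$, and let $\eta>0$ be small in terms of $R$. Constants marked $C_R$ may
depend on $R$, while $C$ and $\kappa$ do not. Denote by $\Xi$ the union of the nine
lattices $-\mu+\frac12\cL$, where $\mu\in\pm M\cup\{0\}$. Distinct points of $\cL$
are at distance at least $\kappa\eta$.

\begin{lem}\label{small}
If $|\re P|\le4R+1$ and $P$ is at distance at least $\delta\le1$ from $\Xi$, then
\[
\log|J(P)|\le\frac{C-\kappa\sum(\re P_i)^2}\eta-\kappa(\im P)^2+C_R\log^2(2/\delta).
\]
\end{lem}

\begin{proof}
Put $\widehat U(y)=U(y|\hat\om)$, where $\hat\om=(2i\ep_1,-2i\ep_2)$. These periods
are within $O(\eta)$ of $2\beta$ and $2/\beta$. Put
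$\Theta(x)=U(x|2\ep_1,2\ep_2)\,\widehat U(ix)$. Then $\cC_\nu=E_\nu\widehat\cC_\nu$,
where the two factors are obtained from \eqref{C2} by replacing
$U(x|2\ep_1,2\ep_2)$ with $\Theta(x)$ and with $1/\widehat U(ix)$. We keep
$4^{-\nu}$ in the second one.

\step1 By \eqref{shift}, the entire function $\Theta$ satisfies
\[
\Theta(x+\ep_1)=e^{i\pi\ep_1x/2}\,\Theta(x-\ep_1),\qquad
\Theta(x+\ep_2)=e^{-i\pi\ep_2x/2}\,\Theta(x-\ep_2).
\]
Hence $\Theta(x)=e^{i\pi x^2/8}\,\theta_3(x/2b\,|\tau)/\theta_3(0|\tau)$, where
$\tau=b^{-2}$ and $\theta_3(y|\tau)=\sum e^{i\pi\tau n^2+2\pi iny}$. Note that
$\im\tau\asymp\eta$. So $|\Theta|e^{-\varphi}$ is doubly periodic, where $\varphi$
is the real quadratic form
\[
\varphi(x)=\frac{\pi(\beta\re x+\eta\im x)^2}{8\beta\eta}+\re\frac{i\pi x^2}8 .
\]
Apply the triple product formula in the strip $|\im y|\le\im\tau/2$, and use
$\sum_{n\ge1}|\log(1-e^{-\kappa\eta n})|=O(1/\eta)$. We obtain
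\[
e^{-C/\eta}\operatorname{dist}(x,Q+2\cL)\le|\Theta(x)|e^{-\varphi(x)}\le e^{C/\eta}.
\]
In $E_\nu$ the terms $\varphi(P)$ cancel, and the forms add up to
$-8\sum\varphi(P_i)+O(1)$. Therefore
\[
\log|E_\nu(P)|\le\frac{C-\kappa\sum(\re P_i)^2}\eta+C_R+16\log\frac1\delta .
\]

\step2 Let $\re y\ge0$ and $|\im y|\le C_R$, and let $y$ be at distance at least
$\delta$ from $i\cL$. Write
$\widehat U(y)={\rm const}\cdot S(y)/\Gamma_2(\hat\om_+/2+y)^2$, where
$S(y)=\Gamma_2(\hat\om_+/2+y)/\Gamma_2(\hat\om_+/2-y)$. The function $S$ satisfies
\[
S(y+\hat\om_1/2)=2\cos(\pi y/\hat\om_2)\,S(y-\hat\om_1/2).
\]
After $O(|y|)$ shifts we reach a point $y_0$ with $|\re y_0|\le\re\hat\om_1/2$ and
$|y_0|\le C_R+C\eta|y|$. There $\log|S(y_0)|=O(1+|y_0|^2)$ by \eqref{barnes}. Each
cosine has modulus between $\kappa\delta$ and $\exp(C_R+C\eta|y|)$. Using
\eqref{barnes} once more, we get
\[
\Bigl|\log|\widehat U(y)|-\tfrac14\re\bigl(y^2(\log y-\tfrac32)\bigr)\Bigr|
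\le C_R(1+|y|)\log\frac{2+|y|}\delta+C\eta|y|^2 .
\]
Now $\widehat\cC_\nu$ has sixteen factors $\widehat U(iP+O(R))$ in the numerator
and four factors $\widehat U(2iP+O(1))$ in the denominator. Since $\widehat U$ is
even, we obtain $\log|\widehat\cC_\nu|=-(\im P)^2\log16$, up to an error of the
same form with $y=iP$.

By \eqref{HNS} and Proposition~\ref{estNS}, the product of the two blocks is at
most $|16q|^{(\im P)^2}\exp(C_R\log^2(2/\delta))$. The errors are absorbed by a
small part of the Gaussian $|q|^{(\im P)^2}$ and by $C_R\log^2(2/\delta)$. Together
with Step~1 this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Convergence was proved in Section~\ref{s3}. Suppose first that $b$ is as above and
$b^2$ is transcendental. For generic $P_i$ let $\delta_0$ be the smaller of $1$ and
the minimal distance between distinct points of $\Xi$. The discs of radius
$\delta_0/4$ about the points of $\Xi$ are disjoint.

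Deform $i\R$ along the boundaries of the discs that it meets. The continued
function $G$ is the integral over this contour, plus or minus the integrals around
those poles which lie on the wrong side of it. These poles have $|\re P|\le4R$, and
a unit square contains $O(\delta_0^{-2})$ of them. On all these contours
Lemma~\ref{small} applies with $\delta=\delta_0/4$. The same holds in the crossed
channel. Replacing $\delta_0$ by the smaller of its two values, we get
\begin{equation}\label{bound}
\log|\cD|\le\frac{C-\kappa\sum(\re P_i)^2}\eta+C_R\log^2(2/\delta_0).
\end{equation}

Fix a point $P^0\in(i\R)^4$ and take $R\ge\max|P_i^0|$. By
Proposition~\ref{entire}, $\log|\cD(P^0)|$ is at most the mean of $\log|\cD|$ over
the polydisc of radius $R$ about $P^0$. The mean of $(\re P_i)^2$ is $R^2/4$.
Further, $\delta_0$ is bounded below by the minimum of $\kappa\eta$ and the
distances from finitely many nonzero linear forms in the $P_i$ to $\frac12\cL$.
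Each of these distances is less than $\delta$ on a fraction at most
$C_R(\delta/\eta)^2$ of the polydisc. So the mean of $\log^2(2/\delta_0)$ is at most
$C_R\log^2(1/\eta)$, and \eqref{bound} gives
\[
\log|\cD(P^0)|\le\frac{C-\kappa R^2}\eta+C_R\log^2(1/\eta).
\]

Choose $R$ with $\kappa R^2>C$. The function $b\mapsto\cD(P^0)$ is holomorphic in
$\re b>0$. By continuity the last inequality holds without the assumption that
$b^2$ is transcendental. So this function tends to zero uniformly as $b$ approaches
the segment $-i[\frac13,\frac12]$. By the Schwarz reflection principle it vanishes
identically. Finally, $\cD$ is holomorphic in the $P_i$ and vanishes on $(i\R)^4$,
so it vanishes for $|\re P_i|<\re Q/4$.
\end{proof}

\section{Concluding remarks}\label{s6}

\begin{itemize}
\item Theorem~\ref{main} concerns the lowest components of four NS multiplets on
the sphere. We have not treated the other components or Ramond fields. The
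decomposition under $\Vir\oplus\Vir$ exists in these cases too, and one would need
the analogue of Step~4 of Theorem~\ref{degNS}.
\item Probability enters only through Lemma~\ref{degVir}. We do not construct a
path integral for super Liouville theory. Any such construction should reproduce
\eqref{G}.
\item The half-line $(-\infty,3/2]$ requires different structure constants and is
not covered here. Neither is modular covariance on the torus, which was tested
numerically in \cite{CMRTZ}.
\end{itemize}

\appendix
\section{Proof of Proposition~\ref{rec}}\label{app}

We show that $H_N\to0$ as $\D\to\infty$, with $c$ and the $\D_i$ fixed. The idea is
to pass to the pillow coordinate of Maldacena, Simmons-Duffin and Zhiboedov
\cite{MSZ}.

Put $z=s^2$. The chain vectors $W,W'$ are series in $s$ with values in the Verma
module and constant term $|\D\rangle$. For $k>0$ they satisfy
\[
L_kW=s^k(L_0+k\D_2-\D_1)W,\qquad L_kW'=s^k(L_0+k\D_3-\D_4)W'.
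\]
Put $\langle X\rangle=(W',XW)/(W',W)$ and $\widetilde F=z^{\D_1+\D_2}F$. Then
$\langle L_0\rangle=z\partial_z\log\widetilde F$. For $f=\sum f_kx^{k+1}$ write
$L[f]=\sum f_kL_k$. If $f\in x\C[x][[s]]$ vanishes at $x=s$, then $L[f]$ multiplies
$W$ by a scalar independent of $\D$.

Let $Y=\sqrt{(1-s/x)(1-sx)}$, and let $[\,\cdot\,]$ denote the constant term in
$x$. Put $K=[1/Y]=\theta_3(q)^2$. Define $w(x)$ by $x\partial_x\log w=1/(KY)$ and
$[\log(w/x)]=0$, so that $w(1/x)=1/w(x)$. For $0<s<1$ this is the elliptic integral
which maps the sphere, cut along $[0,s]$ and $[1/s,\infty]$, onto the annulus
$q^{1/2}<|w|<q^{-1/2}$. On the two sides of $[0,s]$ the values of $w$ have product
$q$, and $Y$ changes sign. So the vector field
\[
(w^n-q^nw^{-n})\,w\partial_w=(w^n-q^nw^{-n})\,KxY\partial_x
\]
is holomorphic in $|x|<1/s$ and vanishes at $0$ and $s$. These properties pass to
its expansion in $s$.

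The Virasoro generators in the coordinate $w$ are
\[
L'_n=L[w^{n+1}/w']-\frac c{12}\operatorname{Res}_x\bigl(\{w,x\}\,w^{n+1}/w'\bigr).
\]
Since $w\equiv x\bmod s$, we have $L_n'=gL_ng^{-1}$, where $g=\exp L[v]$ for some
$v\in s\C[x^{\pm1}][[s]]$. Put $\psi=g^{-1}W$ and $\psi'=g^\dagger W'$, so that
$\langle L_0'\rangle=(\psi',L_0\psi)/(\psi',\psi)$. By the above and the symmetry
$x\mapsto1/x$, both $\psi$ and $\psi'$ are eigenvectors of $L_n-q^nL_{-n}$ for all
$n>0$. The eigenvalues lie in $s\C[[s]]$ and do not depend on $\D$. Normalize both
vectors so that their component along $|\D\rangle$ is $1$.

Put $A_n=L_n/\sqrt{2\D}$, and use the basis of ordered monomials in the $A_{-n}$.
As $\D\to\infty$, the matrices of the $A_n$ and the Gram matrices tend to those of
the Fock module with $[A_n,A_m]=n\delta_{n+m,0}$. The limiting Gram matrices are
invertible. By induction on the order in $s$, the vectors $\psi,\psi'$ have limits,
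and these are killed by $A_n-q^nA_{-n}$. So both limits equal
$\exp\bigl(\sum q^nA_{-n}^2/2n\bigr)|0\rangle$. Hence, coefficientwise,
\begin{equation}\label{limit}
\langle L'_0\rangle-\D\ \longrightarrow\ \sum_{n\ge1}\frac{nq^{2n}}{1-q^{2n}}
=q\partial_q\log\prod_{n\ge1}(1-q^{2n})^{-1/2}.
\end{equation}

It remains to compute $\langle L_0'\rangle$ directly. Write $Y=\sum y_kx^k$, so
that $y_k=y_{-k}$. Put $S_j=\sum_{k>0}k^jy_ks^k$, $\dot K=z\,dK/dz$ and $u=s/x$.
Then $[u/((1-u)Y)]=2\dot K$, and the identity $[u\partial_u(Y/(1-u))]=0$ gives
$[u/Y]=zK-2(1-z)\dot K$. Therefore
\begin{gather*}
S_0=\Bigl[\frac{u-z}Y\Bigr]=-2(1-z)\dot K,\qquad
S_1=\Bigl[\frac{u^2-z}{2(1-u)Y}\Bigr]=2(1-z)\dot K-zK,\\
y_0=\Bigl[\frac{1+z-2u}Y\Bigr]=(1-z)K-2S_0 .
\end{gather*}
The relations for $W,W'$ and the chain rule for the Schwarzian give
\begin{gather*}
\langle L[xY]\rangle=(y_0+2S_0)\langle L_0\rangle+S_1(\D_2+\D_3)-S_0(\D_1+\D_4),\\
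\operatorname{Res}_x\bigl(KxY\{w,x\}\bigr)=\tfrac12K(y_0+S_1)-\tfrac12 .
\end{gather*}
Since $(1-z)K^2z\partial_z=q\partial_q$, we find
\[
\langle L_0'\rangle-\frac c{24}=q\partial_q\log\Bigl(\widetilde F\,
K^{2\sum\D_i-c/4}(1-z)^{\D_2+\D_3}\bigl(z(1-z)\bigr)^{-c/24}\Bigr).
\]
Jacobi's identity states that $z(1-z)K^6=16q\prod(1-q^{2n})^{12}$. With \eqref{H}
it shows that the argument of the logarithm is
$(16q)^{\D-c/24}\prod(1-q^{2n})^{-1/2}H$. Comparing with \eqref{limit}, we conclude
that $q\partial_q\log H\to0$. Hence $H_N\to0$ for all $N\ge1$. \qed

\end{document}
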